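# Gromov's contractibility theorem fails in dimensions twelve and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the group of compactly supported symplectomorphisms of standard $\mathbb R^{2n}$ has infinitely many nonzero homotopy groups for every $n\ge 6$. In the same range, $PU(n+1)\to\mathrm{Symp}(\mathbb{CP}^n)$ is not a weak equivalence. The theorems of Seidel and Evans on $T^*S^2$ and $T^*\mathbb{RP}^2$ also fail in high dimensions. The new families are built from commutators of cotangent lifts of exotic diffeomorphisms, taken in two transverse polarisations.

## 1. Introduction

Write $\mathcal S_n=\mathrm{Symp}_c(\mathbb R^{2n},\omega_0)$. Gromov [Gr] proved three basic theorems in dimension four:

- $\mathcal S_2$ is contractible.
- $\mathrm{Symp}(\mathbb{CP}^2)\simeq PU(3)$.
- A symplectic form on $\mathbb R^4$ that equals $\omega_0$ outside a compact set is the pullback of $\omega_0$ by a compactly supported diffeomorphism.

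By his methods, Seidel [Se] and Evans [Ev] showed that $\mathrm{Symp}_c(T^*S^2)$ and $\mathrm{Symp}_c(T^*\mathbb{RP}^2)$ are weakly equivalent to $\mathbb Z$, generated by the twist. Torricelli [To] uses Evans's theorem to identify a new symplectomorphism with a power of the projective twist, and points out that nothing comparable is known for $T^*\mathbb{CP}^2$. Behind all such classification problems lies a more basic question: can a standard ball support any essential family of symplectomorphisms?

The closest previous results in high dimensions are the following.

- Casals, Keating and Smith [CKS] found nonzero homotopy groups for the symplectomorphism group of a disc with a *nonstandard* form, which has an overtwisted concave end.
- Dimitroglou Rizell and Evans [DE] found essential families in $\mathrm{Symp}_c(T^*S^n)$ for certain $n$, by reparametrising the Dehn twist.

To my knowledge, it was not known for any $n$ that $\mathcal S_n$ has a nonzero homotopy group, or that $\mathrm{Symp}(\mathbb{CP}^n)$ has a homotopy class not coming from $PU(n+1)$.

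**Theorem A.** *For every $n\ge6$, the group $\pi_k\mathcal S_n$ is nonzero for infinitely many $k$. More precisely, put $r=n-6$. For every sufficiently large $j$, and for every $j\geq1$ if $n=6$, there is a $k$ with*
$$24j-2r\le k\le 24j+12r+2$$
*such that multiplication by $7$ on $\pi_k\mathcal S_n$ is not bijective.*

**Theorem B.** *For every $n\ge6$, the map $\pi_kPU(n+1)\to\pi_k\mathrm{Symp}(\mathbb{CP}^n)$ fails to be surjective for infinitely many $k$.*

**Theorem C.** *Let $n\ge 6$ be even, or let $n\ge21$. Then $\mathrm{Symp}_c(T^*\mathbb{RP}^n)$ and $\mathrm{Symp}_c(T^*S^n)$ have infinitely many nonzero homotopy groups. So does the Hamiltonian group of the standard torus $T^{12}$.*

The method also reaches low degrees.

**Theorem D.** *Let $p\ge23$ be a prime with $p\equiv7\pmod 8$. Then $\pi_1\mathcal S_{p-1}$ or $\pi_2\mathcal S_{p-1}$ is nonzero. Moreover, at least one of the following holds.*

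1. *$\mathrm{Symp}_c(\mathbb R^{2p})$ is disconnected.*
2. *Some symplectic form on $\mathbb R^{2p}$ equals $\omega_0$ outside a compact set, but is not the pullback of $\omega_0$ by any compactly supported diffeomorphism.*

I do not know which alternative holds. The contractibility of $\mathcal S_n$ for $n=3,4,5$ is not decided here, nor is Torricelli's conjecture on $T^*\mathbb{CP}^2$.

**Method.** A compactly supported diffeomorphism of $\mathbb R^m$ lifts to a symplectomorphism of $T^*\mathbb R^m$ supported in a tube around a fibre. Exchanging positions and momenta gives a second lift, supported in a transverse tube. Their commutator has compact support. We show that in families its derivative is a Samelson product, which can be essential in $U(m)$. To reach all larger dimensions, we add coordinates twisted by a line bundle and detect the result in $K$-theory.

Commutators with transverse supports go back to the Milnor–Munkres pairing; see [ABK, CKS]. Commutators with cotangent lifts appear in [DE], and symplectic Gromoll maps related to §4 appear in [CKS]. Section 2 is a version of Milnor's topologically trivial vector bundle over a Moore space [Mi, Lemma 9.1]. Section 5 is a twisted mod $p$ version of Bott's computation of Samelson products [Bo].

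**Conventions.** Groups of compactly supported maps have the direct limit $C^\infty$ topology, so compact families have a common compact support. We use polar decomposition to retract $GL(m,\mathbb R)$ to $O(m)$ and $Sp(2n,\mathbb R)$ to $U(n)$. Thus a based map $Y\to\mathcal S_n$ has a *derivative* $Y\wedge S^{2n}\to U(n)$, and similarly for diffeomorphisms.

Throughout, $p\equiv7\pmod8$ is a prime, and
$$m=p-1,\qquad\text{or}\qquad m=p-2\ \text{ and }\ p\ge23. \tag{1}$$
Theorems A and B need only $(m,p)=(6,7)$.

For $k\geq2$, let $P^k=S^{k-1}\cup_pe^k$ be the Moore space, with pinch map $P^k\to S^k$. We write $K$ for complex $K$-theory and $\beta\in\tilde K(S^2)$ for the Bott class, so $\beta^p$ generates $\tilde K(S^{2p})$.

## 2. Diffeomorphisms with essential derivative

Let $\mathrm{Top}(m)$ be the homeomorphism group of $\mathbb R^m$, and let $\Theta_k$ be the group of homotopy $k$-spheres. We use these classical results.

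**(F1)** For $m\geq5$ there is a homotopy fibre sequence
$$\mathrm{Diff}_c(\mathbb R^m)\to\Omega^mO(m)\to\Omega^m\mathrm{Top}(m),$$
whose first map is the derivative (Morlet; see [BL], [KS, Essay V], [CSS]).

**(F2)** For $m\ge 6$, the stabilisation
$$\pi_k(\mathrm{Top}(m)/O(m))\to\pi_k(\mathrm{Top}/O)\cong\Theta_k$$
corresponds under (F1) to the Gromoll map $\pi_{k-m-1}\mathrm{Diff}_c(\mathbb R^m)\to\Theta_k$. It is bijective for $k=m+1$ and surjective for $k=m+2$ [Ce]. In the latter case its kernel is a quotient of $\pi_1$ of the concordance space of $D^m$. That group is $\mathbb Z/2$ for $m\ge11$ [Ig, BW].

**(F3)** For $a\geq2$, the finite group $\Theta_{4a-1}$ has order divisible by $2^{2a-1}-1$. The group $\Theta_{2p}$ is a subquotient of the stable stem $\pi^s_{2p}$ [KM]. For $0<i<4p-5$, the group $\pi_i^s$ has $p$-torsion only if $i=2p-3$. Also $\pi_{4a}(G/\mathrm{Top})=\mathbb Z$ [KS].

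**(F4)** For $k\ge3$ there is an Adams map $P^{k+2p-2}\to P^k$ inducing an isomorphism in $K$-theory [CN].

**Lemma 2.1.** *There is a class $\iota\in\pi_pO(m)$ whose image in $\pi_p\mathrm{Top}(m)$ is divisible by $p$, and whose image in $\pi_pU=\mathbb Z$ is not.*

*Proof.* Since $2$ is a square modulo $p$, the prime $p$ divides $2^{(p-1)/2}-1$. By (F3) with $4a=p+1$, it divides $|\Theta_p|$. By (F2) there is a class $\theta\in\pi_p(\mathrm{Top}(m)/O(m))$ of order $p$ that is stably nonzero.

For the values of $m$ in (1), $\pi_{p-1}O(m)$ is a finite $2$-group [Ke]. So $\theta$ lifts to some $y\in\pi_p\mathrm{Top}(m)$, and $py$ is the image of some $\iota\in\pi_pO(m)$.

The exact sequence
$$0\to\pi_{p+1}(G/\mathrm{Top})\to\pi_p\mathrm{Top}\to\pi_p^s$$
shows that $\pi_p\mathrm{Top}$ has no $p$-torsion. If $\iota=p\iota'$ in $\pi_pO$, then $y=\iota'$ in $\pi_p\mathrm{Top}$. This would make $\theta$ stably zero, a contradiction. Finally, complexification $\pi_pO\to\pi_pU$ is an isomorphism because $p\equiv7\pmod 8$. ∎

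Fix such an $\iota\colon S^p\to O(m)$. For $j\ge0$ put
$$N=p-m+j(2p-2),$$
and assume $N\ge2$. Let
$$v\colon P^N\wedge S^m=P^{p+j(2p-2)}\longrightarrow P^p\longrightarrow S^p$$
be the composite of $j$ Adams maps and the pinch map. It is surjective on $\tilde K^1$. By the Künneth theorem,
$$(v\wedge v)^*\beta^p\ \text{ generates }\ \tilde K(P^N\wedge P^N\wedge S^{2m})\cong\mathbb Z/p. \tag{2}$$

The pinch map followed by a map of degree $p$ is null. Hence $\iota v$ is based null-homotopic in $\mathrm{Top}(m)$. By (F1) there is a based map
$$f\colon P^N\to\mathrm{Diff}_c(\mathbb R^m)\quad\text{with derivative homotopic to }\iota v. \tag{3}$$
After rescaling, every $f_y$ is supported in the open unit ball.

## 3. The commutator

Use coordinates $(q,\xi)$ on $\mathbb R^{2m}$, with $\omega_0=\sum dq_i\wedge d\xi_i$. For $y\in P^N$ define symplectomorphisms
$$a_y(q,\xi)=\big(f_y(q),\,(df_y)_q^{-T}\xi\big),\qquad b_y(q,\xi)=\big((df_y)_\xi^{-T}q,\,f_y(\xi)\big).$$
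They are supported in $\{|q|\le1\}$ and $\{|\xi|\le1\}$ respectively. Put
$$\kappa(y,y')=a_y\,b_{y'}\,a_y^{-1}\,b_{y'}^{-1}.$$
Let
$$\alpha\colon S^p\wedge S^p\to O(m)\subset U(m)\subset U(p)$$
be the Samelson product of $\iota$ with itself, that is, the pointwise commutator.

**Proposition 3.1.** *The formula for $\kappa$ defines a based map $P^N\wedge P^N\to\mathcal S_m$. Its derivative is homotopic to $\alpha\circ(v\wedge v)$.*

*Proof.* We start with an observation about supports. Let $a,b$ be bijections of a set, equal to the identity outside subsets $A,B$ respectively, and put $S=A\cap B$. Then
$$aba^{-1}b^{-1}\ \text{ is the identity outside }\ S\cup a(S)\cup b(S). \tag{4}$$
Indeed, take $x$ outside this union. If $x\in A$, then $x$ and $a^{-1}x$ lie in $A\setminus B$, so $b$ fixes both. If $x\in B$, then $a$ fixes both $x$ and $b^{-1}x$. Otherwise both maps fix $x$. In every case the commutator fixes $x$.

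For our two tubes, $S$ is compact. So $\kappa$ has uniformly compact support. It is the identity if $y$ or $y'$ is the base point.

To compute its derivative, consider the group of pairs $(\phi,\Phi)$, where $\phi$ is a homeomorphism of $\mathbb R^{2m}$ and $\Phi\colon\mathbb R^{2m}\to Sp(2m,\mathbb R)$ is continuous. Such a pair acts on the trivial bundle by
$$(x,e)\mapsto(\phi(x),\Phi(x)e).$$
No relation between $\phi$ and $\Phi$ is required. By the chain rule, $\phi\mapsto(\phi,d\phi)$ is a homomorphism.

We deform the based family $(a_y,da_y)$ through pairs equal to $(\mathrm{id},1)$ over $\{|q|\ge1\}$. First keep the second component fixed, and write $M_y(q)=(df_y)_q^{-T}$. The Alexander isotopy
$$(q,\xi)\mapsto\big(tf_y(q/t),\,M_y(q)\xi\big),\qquad 1\ge t\ge0,$$
deforms $a_y$ to the homeomorphism $(q,\xi)\mapsto(q,M_y(q)\xi)$.

The map
$$M\colon P^N\wedge(D^m/\partial D^m)\to GL(m,\mathbb R)$$
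is homotopic to $\iota v$. It therefore has a based null-homotopy $M^t$ in $\mathrm{Top}(m)$. The homeomorphisms $(q,\xi)\mapsto(q,M^t_y(q)(\xi))$ continue the deformation to the identity. We have reached $(\mathrm{id},da_y)$.

Next replace $da_y(q,\xi)$ by $da_y(q,t\xi)$ and let $t$ decrease to $0$. This gives $\mathrm{diag}((df_y)_q,(df_y)_q^{-T})$. Polar decomposition and (3) deform it to $\iota v(y,q)\in O(m)\subset U(m)$.

In the same way, deform $(b_{y'},db_{y'})$ to $(\mathrm{id},\iota v(y',\xi))$ through pairs supported over $\{|\xi|\le1\}$.

By (4), the commutators of the two deformations have uniformly compact support. Their second components give a based homotopy from $d\kappa$ to the pointwise commutator of $\iota v(y,q)$ and $\iota v(y',\xi)$. This is $\alpha\circ(v\wedge v)$. ∎

## 4. Turning parameters into coordinates

**Lemma 4.1.** *Let $(B,B_0)$ be a finite CW pair and $\nu\to B$ a Hermitian vector bundle. Let $z\mapsto\phi_z$ be a map from the total space of $\nu$ to $\mathcal S_m$, equal to the identity over $B_0$ and outside a compact set.*

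*Then there is a continuous family $\sigma_b\in\mathrm{Symp}_c(\mathbb C^m\oplus\nu_b)$, equal to the identity for $b\in B_0$, whose derivative is homotopic to*
$$(x,z)\longmapsto(d\phi_z)_x\oplus1 .$$
*The homotopy is compactly supported and relative to $B_0$.*

*Proof.* Convolve $\phi_z(x)$ in $z\in\nu_b$ with a radial mollifier of width $\delta$. For small $\delta$, this gives compactly supported diffeomorphisms $\phi^\delta_z$ that depend smoothly on $z$ and are uniformly $C^1$-close to $\phi_z$. Put
$$\Phi_b(x,z)=(\phi^\delta_{\epsilon z}(x),z),\qquad g(x,z)=(d\phi_{\epsilon z})_x\oplus1.$$
The symplectic matrices $g$ are bounded independently of $\delta$ and $\epsilon$. By choosing first $\delta$ and then $\epsilon$ small, we make $d\Phi$ uniformly as close to $g$ as we wish. The forms
$$\omega_t=(1-t)\omega_0+t\Phi^*\omega_0$$
are then uniformly close to $\omega_0$, and hence symplectic.

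Let $\lambda$ be the radial primitive of $\omega_0$. Apply Moser's construction with the compactly supported form $\Phi^*\lambda-\lambda$. It gives compactly supported isotopies $\rho_t$ with $\rho_t^*\omega_t=\omega_0$. These depend continuously on $b$ and are trivial over $B_0$. Set $\sigma=\Phi\rho_1$.

It remains to identify the derivative. For a skew form $\omega'=\omega_0(Q\,\cdot,\cdot)$ near $\omega_0$, put $R(\omega')=Q^{1/2}$. Since $Q$ is self-adjoint with respect to $\omega_0$, we have $R(\omega')^*\omega_0=\omega'$. Consider
$$h_t=\Big[\big(d\Phi\cdot R(\omega_1)^{-1}\big)\circ\rho_t\Big]\cdot\Big[\big(R(\omega_t)\circ\rho_t\big)\cdot d\rho_t\Big].$$
Both brackets are symplectic matrices, and $h_1=d\sigma$. The map $h_0$ is uniformly close to $g$, so it is joined to $g$ by $g\exp(s\log(g^{-1}h_0))$. Finally, deform $\epsilon$ to $1$ in the formula for $g$. ∎

## 5. An obstruction in $K$-theory

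**Proposition 5.1.** *Let $(Z,A)$ be a finite CW pair such that $Z/A$ is a double suspension and $pK(Z,A)=0$. Let $w\colon Z/A\to S^{2p}$ be a based map. Let $\nu=L_1\oplus\dots\oplus L_r$ be a sum of complex line bundles on $Z$, with $r\geq0$.*

*If the automorphism $(\alpha w)\oplus1$ of $\mathcal V=\mathbb C^p\oplus\nu$ is homotopic to the identity relative to $A$, then*
$$\prod_{i=1}^r(1-L_i^p)\cdot w^*\beta^p=0\quad\text{in }K(Z,A).$$

*Proof.* **Step 1: the null-homotopy gives a vector bundle.** Let $E\to S^{p+1}$ be the complex bundle of rank $p$ with clutching function $\iota$. Put $W=S^{p+1}\vee S^{p+1}$. Give $D^2$ a base point on its boundary, and let
$$\chi\colon(S^{2p}\wedge D^2,\ S^{2p}\wedge S^1)\to(S^{p+1}\times S^{p+1},\ W)$$
be a characteristic map for the top cell.

Whitehead products in $BU(p)$ correspond, up to sign, to Samelson products in $U(p)$ [Wh, X.7]. So we can orient $\chi$ so that the pullback of $E\vee E$ to $S^{2p}\wedge S^1$ has clutching function $\alpha$.

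Consider the map
$$Z\times D^2\to Z\times S^{p+1}\times S^{p+1},\qquad(z,s)\mapsto\big(z,\chi(w(z)\wedge s)\big).$$
It sends $\partial=(Z\times S^1)\cup(A\times D^2)$ into $Z\times W$. Use this restriction to form
$$C=(Z\times W)\cup_\partial(Z\times D^2).$$
The space $C$ comes with a map to $Z\times S^{p+1}\times S^{p+1}$.

The pullback of $(E\vee E)\oplus\nu$ to $\partial$ is the mapping torus of $(\alpha w)\oplus1$, extended as a product over $A\times D^2$. By hypothesis it is isomorphic to the pullback of $\mathcal V$. Therefore $(E\vee E)\oplus\nu$ extends to a vector bundle $T$ on $C$.

**Step 2: the ring $K(C)$.** The restriction $K^*(C)\to K^*(Z\times W)$ is surjective, because the restriction from $Z\times S^{p+1}\times S^{p+1}$ is. Its kernel in degree zero is therefore
$$J=\tilde K\big((Z/A)\wedge S^2\big)=\beta\cdot K(Z,A).$$
In particular $pJ=0$.

Let $x_1,x_2\in K(C)$ be the pullbacks of $[E]-p$ from the two spheres. Then
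$$[T]=[\mathcal V]+x_1+x_2+\beta\zeta\qquad\text{for some }\zeta\in K(Z,A).$$
By Lemma 2.1, the class $u=x_1x_2\in J$ equals $\beta\cdot w^*\beta^p$ times an integer prime to $p$.

By excision, $K(C)$ acts on $J$ through its restriction to $Z\times D^2\simeq Z\times\{*\}$. The classes $x_i$ and all elements of $J$ restrict to zero there. Hence
$$x_iJ=0,\qquad J^2=0.$$

**Step 3: exterior powers.** Write $\lambda_{-t}=\sum_k(-t)^k\lambda^k$, and let $\psi^k$ be the Adams operations. For any class $y$,
$$\lambda_{-t}(\beta y)=1-\sum_{k\ge1}\beta\,\psi^k(y)\,t^k .$$
For a line bundle $y$ this follows by expanding $(1-t(1+\beta)y)/(1-ty)$. The general case follows from the splitting principle and $\beta^2=0$.

Put $e=(p-1)/2$, which is odd. Applying the formula on $S^{p+1}$ gives
$$\lambda_{-t}(x_i)=1-x_i\,\ell(t),\qquad \ell(t)=\sum_{k\ge1}k^et^k.$$
Multiplicativity of $\lambda_{-t}$ and Step 2 now give
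$$\lambda_{-t}(T)-\lambda_{-t}(\mathcal V+x_1)-\lambda_{-t}(\mathcal V+x_2)+\lambda_{-t}(\mathcal V)=\lambda_{-t}(\mathcal V)\,F(t),$$
where
$$F(t)=u\,\ell(t)^2-\sum_{k\ge1}\beta\,\psi^k(\zeta)\,t^k\ \in J[[t]].$$

The four classes on the left are represented by actual vector bundles, so the left side is a polynomial in $t$. Thus
$$(1-t)^p\prod_i(1-L_it)\,F(t)$$
is a polynomial. Multiply by $\prod_i(1-L_it)^{p-1}$ and use $pJ=0$. We find that
$$(1-t^p)\prod_i(1-L_i^pt^p)\,F(t)\quad\text{is a polynomial.} \tag{5}$$

**Step 4: exponents divisible by $p$.** Since $Z/A$ is a double suspension, we can write $\zeta=\beta\zeta'$. Hence
$$\psi^{pk}(\zeta)=pk\,\beta\,\psi^{pk}(\zeta')=0.$$
The coefficient of $t^{pk}$ in $\ell(t)^2$ is
$$\sum_{i=1}^{pk-1}i^e(pk-i)^e\equiv-\sum_{i=1}^{pk-1}i^{p-1}\equiv-(p-1)k\equiv k\pmod p.$$
So, with $s=t^p$, the terms of $F$ with exponent divisible by $p$ sum to $us/(1-s)^2$.

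Extracting these terms from (5) shows that
$$\frac{u\,s\prod_i(1-L_i^ps)}{1-s}$$
is a polynomial. All its coefficients of sufficiently high degree equal $u\prod_i(1-L_i^p)$. This class therefore vanishes, which proves the proposition. ∎

## 6. Proofs of Theorems A, B and C

All three follow from one statement.

**Theorem 6.1.** *Let $M$ be a symplectic manifold with a symplectic circle action, possibly trivial, and a fixed point $x_0$. Assume the following.*

- *The fixed subspace of $T_{x_0}M$ has real dimension $2m$, with $(m,p)$ as in (1).*
- *For an invariant compatible almost complex structure, there is an equivariant isomorphism $TM\oplus\mathbb C\cong\Lambda\otimes U$. Here $\Lambda$ is an equivariant complex line bundle and $U$ is a representation.*

*Let $\mathcal H\subset\mathrm{Symp}_c(M)$ be a subgroup that is normalised by the circle and contains all symplectomorphisms supported in some neighbourhood of $x_0$. Then multiplication by $p$ on $\pi_k\mathcal H$ fails to be bijective for infinitely many $k$.*

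*Proof.* **Normalisations.** Write $V=T_{x_0}M=\mathbb C^m\oplus V'$, where $V'$ has nonzero weights $k_1,\dots,k_r$. Choose an equivariant Darboux ball $\mathbb B\subset V$ inside the given neighbourhood of $x_0$. Take the almost complex structure to be standard on $\mathbb B$, and the isomorphism $TM\oplus\mathbb C\cong\Lambda\otimes U$ to be unitary.

After tensoring $\Lambda$ and $U$ with opposite characters, we can trivialise $\Lambda$ equivariantly over $\mathbb B$. Evaluation at $x_0$ then identifies $U$ with $V\oplus\mathbb C$. After a radial deformation and a shrinking of $\mathbb B$, the isomorphism is the identity over $\mathbb B$.

**A twisted family.** Each $1-(1+y)^{pk_i}$ is nonzero in the integral domain $\mathbb F_p[[y]]$. So we can choose $d$ with
$$\prod_i\big(1-(1+y)^{pk_i}\big)\ne0\quad\text{in }\mathbb F_p[y]/(y^{d+1}). \tag{6}$$
Let $X=\mathbb{CP}^d$. Associating $V'$ to the Hopf circle bundle gives
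$$\nu=\bigoplus_iL^{k_i},$$
where $L=1+y$ and $K(X)=\mathbb Z[y]/(y^{d+1})$. Choose a real bundle $\nu'$ and an isometric trivialisation $\nu\oplus\nu'\cong X\times\mathbb R^c$. The numbers $d$ and $c$ do not depend on $j$.

Take $j$ large enough that $N\ge c+4$. Then
$$P^N\wedge P^N=S^c\wedge Y,\qquad Y=P^{N-c}\wedge P^N,$$
where $S^c=\mathbb R^c/\{|z|\ge1\}$. Using the disc and sphere bundles of $\nu'$, put
$$(B,B_0)=(D\nu',S\nu')\times(Y,*).$$
Pull back $\nu$ and the Hopf circle bundle to $B$, and call the latter $\tilde B$. The formula
$$(z,z',\eta)\mapsto\kappa\big((z,z')\wedge \eta\big),\qquad z\in\nu,\ z'\in D\nu',\ \eta\in Y,$$
defines a map to $\mathcal S_m$ as in Lemma 4.1.

Apply that lemma, and conjugate by a dilation to put all supports inside $\mathbb B$. We obtain a section $\sigma$ of the bundle of groups
$$\tilde B\times_{S^1}\mathcal H\to B,$$
equal to the identity over $B_0$.

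The Thom space of $\mathbb C^m\oplus\nu$ over $(B,B_0)$ is
$$\mathrm{Th}\cong X_+\wedge P^N\wedge P^N\wedge S^{2m}.$$
Let $w_0\colon\mathrm{Th}\to S^{2p}$ be the map that forgets $X$ and applies $v\wedge v$. By Proposition 3.1 and Lemma 4.1, the derivative of $\sigma$ in the Darboux ball is homotopic to $(\alpha w_0)\oplus1$. By (2) and (6),
$$\prod_i(1-L^{pk_i})\cdot w_0^*\beta^p\neq0\quad\text{in }\tilde K(\mathrm{Th})\cong\mathbb F_p[y]/(y^{d+1}). \tag{7}$$

**The family is essential.** Suppose there is a homotopy of sections $\sigma^t$, relative to $B_0$, with $\sigma^0=\mathrm{id}$ and $\sigma^1=\sigma$. Choose an invariant compact codimension-zero submanifold $M_0$ whose interior contains $\mathbb B$ and all the supports. Let
$$Z=\tilde B\times_{S^1}M_0.$$
Let $A\subset Z$ be the union of the fibrewise boundary and the part over $B_0$.

The space $Z/A$ is a smash product with $P^N$. It is therefore a double suspension, and $H^1(Z,A)=0$. Also $pK(Z,A)=0$, since for odd $p$ the identity of $P^N$ has order $p$ stably.

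Each $\sigma^t$ is a map $Z\to Z$ over $B$ that fixes $A$. Put $\mathcal U=\mathbb C^{m+1}\oplus\nu$, which is pulled back from $B$. The unitary part of the fibrewise derivative of $\sigma^t$, together with the identity of $\mathbb C$, gives isomorphisms
$$\Lambda\otimes\mathcal U\to(\sigma^t)^*\Lambda\otimes\mathcal U. \tag{8}$$

Consider the line bundle $\mathrm{Hom}(\Lambda,(\sigma^t)^*\Lambda)$ on $Z\times[0,1]$. It is canonically trivial over $Z\times\{0\}$ and $A\times[0,1]$. The chosen trivialisation of $\Lambda|_{\mathbb B}$ also trivialises it over $Z\times\{1\}$. Since $H^1(Z,A)=0$, these trivialisations extend over $Z\times[0,1]$.

Thus (8) becomes a homotopy of automorphisms of $\mathcal U$, relative to $A$. It shows that $(\alpha w)\oplus1$ is null-homotopic, where $w$ is the composite
$$Z/A\xrightarrow{\ \text{collapse}\ }\mathrm{Th}\xrightarrow{\ w_0\ }S^{2p}.$$
If $m=p-2$, add one more trivial line. Proposition 5.1 then says that the class (7) pulls back to zero in $K(Z,A)$.

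However, this pullback is injective. Under the Thom isomorphism it is the Gysin map $K(B,B_0)\to K(Z,A)$ of the section defined by $x_0$. Integration along the almost complex fibres of $Z\to B$ is a left inverse. This contradiction shows that $\sigma$ is essential.

**Homotopy groups.** The obstructions to a null-homotopy of $\sigma$ lie in $H^k(B,B_0;\pi_k\mathcal H)$. The coefficients are untwisted because $S^1$ is connected. Apart from the base point, the cells of $B/B_0$ have dimensions
$$2N-2r-2\le k\le2N-2r+2d. \tag{9}$$
Moreover $H_*(B,B_0)$ is killed by $p$. If $p$ acted bijectively on $\pi_k\mathcal H$ for all $k$ in (9), every obstruction group would vanish. So it fails to do so for some $k$ in (9). Now let $j\to\infty$. ∎

**Proof of Theorem A.** Take $(m,p)=(6,7)$ and $M=\mathbb C^6\oplus\mathbb C^r$, with the circle acting by scalars on $\mathbb C^r$. The product in (6) is $\pm y^{7r}$, so we may take $d=7r$. With $N=1+12j$, the range (9) is the stated one. For $r=0$ we can take $c=0$, so every $j\geq1$ is allowed. ∎

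**Proof of Theorem B.** Let $M=\mathbb P(\mathbb C^7\oplus\mathbb C^{n-6})$, with the circle acting by scalars on the second summand. The Euler sequence gives an equivariant isomorphism
$$TM\oplus\mathbb C\cong\mathcal O(1)\otimes\mathbb C^{n+1}.$$
Choose distinct points $x_0,x_1\in\mathbb P(\mathbb C^7)$. Let $\mathcal H$ consist of the symplectomorphisms that fix $x_1$ and have identity derivative there. By Theorem 6.1, $\mathcal H$ has infinitely many nonzero homotopy groups.

Evaluation on a unitary frame at $x_1$ is a fibration from $\mathrm{Symp}(M)$ to the symplectic frame bundle, with fibre $\mathcal H$. Its restriction to $PU(n+1)$ is a homotopy equivalence, because $PU(n+1)$ acts simply transitively on unitary frames. Hence, for $k\ge1$,
$$\pi_k\mathrm{Symp}(\mathbb{CP}^n)\cong\pi_kPU(n+1)\oplus\pi_k\mathcal H.\qquad∎$$

**Proof of Theorem C.** Take $(m,p)=(6,7)$ if $n$ is even, and $(m,p)=(21,23)$ if $n$ is odd. Let the circle act on
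$$\mathbb R^{n+1}=\mathbb R^{m+1}\oplus\mathbb C^{(n-m)/2}$$
by scalars on the second summand. It then acts on $T^*Q$, for $Q=S^n$ or $\mathbb{RP}^n$. Take $x_0$ in the fixed $S^m$ or $\mathbb{RP}^m$ of the zero section.

Equivariantly, $TQ\oplus\mathbb R$ is a real line bundle tensored with $\mathbb R^{n+1}$, and $T(T^*Q)$ is the pullback of $TQ\otimes\mathbb C$. So Theorem 6.1 applies.

For $T^{12}$, use the trivial action and the fact that $\pi_k\mathrm{Ham}=\pi_k\mathrm{Symp}$ for $k\ge2$. ∎

## 7. Proof of Theorem D

**A two-dimensional family.** Take $m=p-2$ and $j=0$, so that $N=2$. For odd $p$ there is a splitting $P^2\wedge P^2\simeq P^4\vee P^3$ [Ne, §6]. Restrict $\kappa$ to $P^4=S^2\wedge P^2$, and apply Lemma 4.1 to the trivial line bundle over $P^2$. This gives a based map
$$\sigma\colon P^2\to\mathcal S_{p-1}.$$
Its derivative is homotopic to $\alpha w$ for a map $w\colon P^{2p}\to S^{2p}$. Since $\tilde K(P^3)=0$, (2) shows that $w^*\beta^p\neq0$. By Proposition 5.1 with $r=0$,
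$$d\sigma\oplus1\colon P^2\to\Omega^{2p-2}Sp(2p,\mathbb R)\quad\text{is essential.} \tag{10}$$
In particular $\sigma$ is essential, which proves the first assertion.

The map $\sigma$ consists of a loop $\gamma$ and a null-homotopy of its $p$-fold concatenation. We may take both to be smooth, by mollifying and applying Moser's argument as in §4.

**Suspending loops.** Let $\eta=(\eta_t)_{t\in\mathbb R}$ be a smooth loop in $\mathcal S_{p-1}$, equal to the identity for large $|t|$. Let $H_t$ be its compactly supported Hamiltonian. With the appropriate sign convention for $H$,
$$\Gamma_\eta(x,t,\tau)=\big(\eta_t(x),\ t,\ \tau+H_t(\eta_t(x))\big)$$
is a symplectomorphism of $\mathbb R^{2p}$. It commutes with translations in $\tau$. It is supported in a *tube*, by which we mean a compact subset of $\mathbb R^{2p-1}$ times the $\tau$-axis.

The derivative $d\Gamma_\eta$ does not depend on $\tau$, so it is a point of
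$$\mathcal M=\Omega^{2p-1}Sp(2p,\mathbb R).$$
It is block triangular. Conjugating it by the symplectic scalings of $(t,\tau)$ deforms it to $d\eta_t\oplus1$, continuously in $\eta$.

**Extending $\Gamma_\gamma$.** The diffeomorphism $(x,t)\mapsto(\gamma_t(x),t)$ represents an element of $\pi_0\mathrm{Diff}_c(\mathbb R^{2p-1})=\Theta_{2p}$ that is killed by $p$. By (F3), this element is zero.

Trace out an isotopy from the identity in the $\tau$-direction, and then slowly switch on the term $H_t$. This gives a diffeomorphism $\Psi_0$ supported in a tube, with
$$\Psi_0=\mathrm{id}\ \text{ for }\tau\ll0,\qquad\Psi_0=\Gamma_\gamma\ \text{ for }\tau\gg0.$$
The form $\Psi_0^*\omega_0$ equals $\omega_0$ outside a compact set.

Assume that alternative 2 fails. Then we can precompose $\Psi_0$ with a compactly supported diffeomorphism to obtain a symplectomorphism $\Psi$ with the same behaviour at infinity. We show that alternative 1 holds.

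**A compactly supported symplectomorphism.** Let $\Psi'$ be the product of $p$ translates of $\Psi$ in the $t$-direction, with disjoint supports. For $\tau\gg0$ it equals $\Gamma_{\eta^1}$, where $\eta^1$ is a $p$-fold concatenation of $\gamma$. The two-cell of $\sigma$ gives loops $\eta^s$, $0\le s\le1$, joining the constant loop to $\eta^1$.

The isotopy $s\mapsto\Gamma_{\eta^s}$ has a unique Hamiltonian $F_s$ supported in a tube. By uniqueness, $F_s$ is independent of $\tau$. Multiply it by a function of $\tau$ that is $0$ for $\tau\ll0$ and $1$ for $\tau\gg0$. The resulting Hamiltonian vector field is bounded. Its flow $\Xi_s$ is therefore defined, equals the identity for $\tau\ll0$, and equals $\Gamma_{\eta^s}$ for $\tau\gg0$. Hence
$$\phi=\Xi_1^{-1}\Psi'\in\mathcal S_p .$$

**Its derivative is essential.** Regard $d\Psi'$ and $d\Xi_1$ as paths in $\mathcal M$, parametrised by $\tau$. Both run from the constant map to $d\Gamma_{\eta^1}$. The family $d\Xi_s$ shows that the second path is homotopic, relative to its endpoints, to $s\mapsto d\Gamma_{\eta^s}$.

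So, up to homotopy, the map (10) is given by the loop $d\Gamma_\gamma$ together with the null-homotopy $d\Xi_1$ of its $p$-fold concatenation.

Suppose $d\phi\colon S^{2p}\to Sp(2p,\mathbb R)$ were null-homotopic. We have
$$d\Psi'=(d\Xi_1\circ\phi)\cdot d\phi,$$
and $\phi$ is linearly homotopic to the identity through compactly supported maps. Thus the paths $d\Xi_1$ and $d\Psi'$ would be homotopic relative to their endpoints.

But $d\Psi'$ is the $p$-fold concatenation of the null-homotopy $d\Psi$ of $d\Gamma_\gamma$. Following $d\Psi$ backwards would then contract the map (10), a contradiction. So $d\phi$ is essential, and $\phi$ is not in the identity component of $\mathcal S_p$. ∎

## References

- **[ABK]** P. Antonelli, D. Burghelea, P. Kahn, *The non-finite homotopy type of some diffeomorphism groups*, Topology 11 (1972).
- **[BL]** D. Burghelea, R. Lashof, *The homotopy type of the space of diffeomorphisms I*, Trans. Amer. Math. Soc. 196 (1974).
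- **[Bo]** R. Bott, *A note on the Samelson product in the classical groups*, Comment. Math. Helv. 34 (1960).
- **[BW]** M. Bökstedt, F. Waldhausen, *The map $BSG\to A(\ast)\to QS^0$*, Ann. of Math. 126 (1987).
- **[Ce]** J. Cerf, *La stratification naturelle des espaces de fonctions différentiables réelles et le théorème de la pseudo-isotopie*, Publ. Math. IHÉS 39 (1970).
- **[CKS]** R. Casals, A. Keating, I. Smith, *Symplectomorphisms of exotic discs*, arXiv:1703.05403.
- **[CN]** F. Cohen, J. Neisendorfer, *Note on desuspending the Adams map*, Math. Proc. Cambridge Philos. Soc. 99 (1986).
- **[CSS]** D. Crowley, T. Schick, W. Steimle, *The derivative map for diffeomorphism of disks: an example*, arXiv:2012.13634.
- **[DE]** G. Dimitroglou Rizell, J. D. Evans, *Exotic spheres and the topology of symplectomorphism groups*, J. Topol. 8 (2015).
- **[Ev]** J. D. Evans, *Symplectic mapping class groups of some Stein and rational surfaces*, J. Symplectic Geom. 9 (2011).
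- **[Gr]** M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).
- **[Ig]** K. Igusa, *The stability theorem for smooth pseudoisotopies*, K-Theory 2 (1988).
- **[Ke]** M. Kervaire, *Some nonstable homotopy groups of Lie groups*, Illinois J. Math. 4 (1960).
- **[KM]** M. Kervaire, J. Milnor, *Groups of homotopy spheres I*, Ann. of Math. 77 (1963).
- **[KS]** R. Kirby, L. Siebenmann, *Foundational essays on topological manifolds, smoothings, and triangulations*, Princeton, 1977.
- **[Mi]** J. Milnor, *Microbundles I*, Topology 3, suppl. 1 (1964).
- **[Ne]** J. Neisendorfer, *Primary homotopy theory*, Mem. Amer. Math. Soc. 232 (1980).
- **[Se]** P. Seidel, *Symplectic automorphisms of $T^\ast S^2$*, arXiv:math/9803084.
- **[To]** B. C. Torricelli, *Model projective twists and generalised lantern relations*, arXiv:2008.02758.
- **[Wh]** G. W. Whitehead, *Elements of homotopy theory*, Springer, 1978.
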